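\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\bFp}{\overline{\mathbf{F}}_p}
\newcommand{\mcB}{\mathscr{B}}
\newcommand{\mcE}{\mathscr{E}}
\newcommand{\mcF}{\mathscr{F}}
\newcommand{\mcG}{\mathscr{G}}
\newcommand{\mcH}{\mathscr{H}}
\newcommand{\mcL}{\mathscr{L}}
\newcommand{\mcN}{\mathscr{N}}
\newcommand{\mcP}{\mathscr{P}}
\newcommand{\bfv}{\boldsymbol{v}}
\newcommand{\bfz}{\boldsymbol{z}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
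\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Short sums of homogeneous trace functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $\chi$ be a character of order $\Delta\geq 2$ modulo a prime $p$,
  and let $F$ be a form in $n$ variables which is not a constant times a
  $\Delta$-th power. We show that the sum of $\chi(F(x))$ over $[1,H]^n$
  has a power saving when $H\geq p^{1/2-1/(2n)+\kappa}$. This lowers the
  exponent $1/2-1/(2(n+1))$ of Pierce and Xu in every dimension. The same
  bound holds for every homogeneous trace function without trivial
  component. Hence Deligne's equidistribution theorem holds along the
  rational points of bounded height of projective space, once their
  number exceeds the square root of the number of points modulo $p$ by a
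  small power of $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Character sums at forms}

Many questions on the distribution of integer points modulo a prime $p$
lead to sums
\[
  \sum_{x\in[1,H]^n}\Phi(x),
\]
where $\Phi$ is an oscillating function on $\Fp^n$ of algebraic origin.
Completion and the Riemann Hypothesis over finite fields typically give
cancellation when $H$ is a little larger than $p^{1/2}$
(see~\cite{FK}). To go below this range, one needs some additional
structure. We consider functions which are \emph{homogeneous}, the basic
case being
\[
  \Phi(x)=\chi(F(x))
\]
for a non-trivial multiplicative character $\chi$ and a form $F$.

For $n=1$, Burgess~\cite{Burgess} proved cancellation for
$H\geq p^{1/4+\kappa}$. His exponent was extended to binary quadratic
forms by Chang~\cite{Chang}, and to products of $n$ independent linear
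forms by Bourgain and Chang~\cite{BC} (over $\Fp$) and by Chu~\cite{Chu1}
(over $\bFp$). Chu~\cite{Chu2} also treats much smaller boxes when the
singular locus has very large codimension compared with the degree. For
general forms of arbitrary degree, the best result in the literature is
due to Pierce and Xu~\cite{PX}, who require
\begin{equation}\label{eq-px}
  H\geq p^{\frac12-\frac{1}{2(n+1)}+\kappa}.
\end{equation}
This exponent goes back, in a special case, to Davenport and
Lewis~\cite{DL}. Pierce and Xu show that a stronger stratification of the
complete sums in their argument would not change it, and they raise the
problem of reaching the exponent $1/4$.

We lower the exponent in~\eqref{eq-px} for all $n\geq 2$. Throughout the
paper, we put
\[
  \beta_n=\frac12-\frac1{2n}.
\]
Here is the simplest form of our results.

\begin{theorem}\label{th-simple}
  Let $n\geq 2$ and $0<\kappa\leq 1/4$. Let $\chi$ be a character modulo
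  $p$ of order $\Delta\geq 2$, and let $F\in\Fp[X_1,\ldots,X_n]$ be a form
  of degree $d$ which is not a constant times a $\Delta$-th power. For
  $p^{\beta_n+\kappa}\leq H\leq p$, we have
  \[
    \sum_{x\in[1,H]^n}\chi(F(x))\ll H^np^{-c\kappa^2},
  \]
  where $c>0$ depends only on $n$, and the implied constant only on $n$,
  $d$ and $\kappa$.
\end{theorem}

\begin{remark}
  (1) For $n=2$, $3$, $4$, $5$, the exponents $1/3$, $3/8$, $2/5$, $5/12$
  of~\eqref{eq-px} become $1/4$, $1/3$, $3/8$, $2/5$.

  (2) The condition on $H$ reads $H^n\geq p^{(n-1)/2+n\kappa}$. Thus the
  number of terms is compared with the square root of $|\Pp^{n-1}(\Fp)|$,
  as the length of an interval is compared with $p^{1/2}$ in the
  P\'olya--Vinogradov inequality.
\end{remark}

As in most work on this subject, we use the shift by a product $uv$, which
is due to Vinogradov and Karatsuba (see~\cite{FI}). Three further steps
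account for the exponent and for the generality of the statements below.

\begin{itemize}
\item The multiplier $u$ is usually a free variable, and the complete sums
  then have $n$ variables. We take $u$ to be a linear function of the
  point, namely $u=(x_1-ax_2)/q$ for a small integer $a$ and a small prime
  $q$. The complete sums then have $n-1$ variables. This makes sense only
  where $q\mid x_1-ax_2$, but these lattices cover the box evenly, with a
  power saving. Inserting such a divisibility condition by Tur\'an's
  variance method is a familiar device in multiplicative number theory
  (see~\cite{Katai}).

\item The complete sums are stratified by computing their moments. This
  principle is due to Xu~\cite{Xu}, and we apply it in the general form
  proved by Fouvry, Kowalski, Michel and Sawin~\cite{FKMS}.

\item For an arbitrary trace function, we lower the dimension by covering
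  the cube evenly with rational hyperplanes of small height. Covering by
  such hyperplanes is used in counting rational points (see, e.g.,
  Heath-Brown~\cite{HB}). Here it turns the exponent $\beta_n$ exactly
  into $\beta_{n-1}$. A second use of Xu's principle controls the
  hyperplanes on which the function stops oscillating.
\end{itemize}

\begin{remark}
  Our results fall short of a full answer to the problem of Pierce and Xu
  in two ways. We do not reach the exponent $1/4$ when $n\geq 3$.
  Moreover, their bound holds for boxes in any position, whereas we need
  at least two of the variables to range over intervals near the origin.
\end{remark}

\subsection{Boxes and trace functions}

For a function $\Phi$ on $\Fp^n$, a bounded set $\Omega\subset\Rr^n$ and a
polynomial $g\in\Rr[X_1,\ldots,X_n]$, we write
\[
  S(\Phi,\Omega,g)=\sum_{x\in\Omega\cap\Zz^n}\Phi(x)e(g(x)),
\]
and we denote by $S^*(\Phi,\Omega,g)$ the same sum restricted to primitive
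vectors.

Our first general statement concerns boxes of any shape. Write
$F=G^{\Delta}F_0$, where $F_0$ is free of $\Delta$-th powers.
Following~\cite{PX}, we say that $F$ is \emph{admissible} if $F_0$ is not
a polynomial in $n-1$ linear forms over $\Fp$.

\begin{theorem}[Boxes]\label{th-boxes}
  Let $n\geq 2$, $t\geq 0$ and $\kappa>0$. Let $\chi$ have order
  $\Delta\geq 2$, and let $F$ be an admissible form of degree $d$. Suppose
  that
  \[
    1\leq H_1\leq\cdots\leq H_n\leq p^{1/2},\qquad
    H_1\cdots H_n\geq p^{(n-1)/2+\kappa}.
  \]
  Let $N_3$, \ldots, $N_n$ be any real numbers, and let $\Omega$ be a
  convex subset of
  \begin{equation}\label{eq-box}
    [-H_1,H_1]\times[-H_2,H_2]\times\prod_{i=3}^n[N_i-H_i,N_i+H_i].
  \end{equation}
  For any $g$ of degree at most $t$, we have
  \[
    S(\chi\circ F,\Omega,g)\ll H_1\cdots H_n\,p^{-c\kappa^2},
  \]
  where $c=c(n,t)>0$, and the implied constant depends only on $n$, $d$,
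  $t$ and $\kappa$.
\end{theorem}

\begin{remark}
  The corresponding condition in~\cite{PX} is
  $H_1\cdot H_1\cdots H_n\geq p^{n/2+\kappa}$, so we gain a factor
  $p^{1/2}/H_1$ in the volume. Polynomial phases were introduced in this
  problem by Pierce~\cite{Pierce}.
\end{remark}

Our second general statement concerns trace functions. The conventions on
sheaves and on their complexity are recalled in Section~\ref{sec-prelim}.

\begin{definition}[Homogeneous trace functions]\label{def-hom}
  Let $P\in\Fp[X_1,\ldots,X_n]$ be a non-constant form, and let $\mcF$ be
  a lisse $\ell$-adic sheaf on the open set $\{P\neq0\}$ of $\Aa^n$, pure
  of weight $0$. For a finite extension $k$ of $\Fp$, let $\Phi(x;k)$ be
  its trace function, extended by zero to $k^n$. We call
  $\Phi=\Phi(\,\cdot\,;\Fp)$ a \emph{homogeneous trace function} if there
  is a character $\omega$ of $\Fp^{\times}$, possibly trivial, such that
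  \[
    \Phi(\lambda x;k)=\omega(N_{k/\Fp}(\lambda))\,\Phi(x;k)
  \]
  for all $k$, all $\lambda\in k^{\times}$ and all $x\in k^n$. We say that
  $\Phi$ is \emph{oscillating} if no geometric irreducible component of
  $\mcF$ is trivial. The \emph{complexity} of $\Phi$ is the sum of
  $\deg P$ and of the complexity of the extension by zero of $\mcF$.
\end{definition}

\begin{theorem}[Trace functions]\label{th-trace}
  Let $n\geq 2$, $t\geq 0$ and $0<\kappa\leq 1/4$. Let $\Phi$ be an
  oscillating homogeneous trace function on $\Fp^n$. Suppose that
  $p^{\beta_n+\kappa}\leq H\leq p$. For any convex set
  $\Omega\subset[-H,H]^n$ and any $g$ of degree at most $t$, we have
  \[
    S(\Phi,\Omega,g)\ll H^np^{-c\kappa^2},\qquad
    S^*(\Phi,\Omega,g)\ll H^np^{-c\kappa^2},
  \]
  where $c=c(n,t)>0$, and the implied constants depend only on $n$, $t$,
  $\kappa$ and the complexity of $\Phi$.
\end{theorem}

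\begin{remark}
  (1) There is no further hypothesis on the monodromy group or on the
  ramification.

  (2) Theorem~\ref{th-simple} is the case $P=F$, $\mcF=\mcL_{\chi(F)}$ and
  $\omega=\chi^d$. This sheaf has complexity bounded in terms of $n$ and
  $d$, and it is geometrically trivial only if $F$ is a constant times a
  $\Delta$-th power.

  (3) For $\Phi(x)=K(x_1/x_2)$, where $K$ is an irreducible trace function
  with non-solvable monodromy, the type I estimate of~\cite{FKMS} gives
  cancellation for $H\geq p^{1/3+\kappa}$. That estimate also allows
  arbitrary coefficients in one variable, which we do not.
\end{remark}

\subsection{Frobenius classes at points of small height}

The height of a point of $\Pp^{n-1}(\Qq)$ is $\max|x_i|$, where $x$ is a
primitive integral vector representing it. Fix a reductive group
$G\subset\mathbf{GL}_N(\Cc)$, not necessarily connected, and a maximal
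compact subgroup $G_c$. Suppose that, for each $p$ in an infinite set of
primes, we are given a lisse sheaf $\mcF_p$, pure of weight $0$, on the
complement $U_p$ of a hypersurface in $\Pp^{n-1}_{\Fp}$. Assume that its
arithmetic and geometric monodromy groups are both equal to $G$, and that
its pullback to the cone over $U_p$ has bounded complexity in the sense of
Definition~\ref{def-hom}. Each $x\in U_p(\Fp)$ then has a Frobenius
conjugacy class $\theta_p(x)$ in $G_c$.

\begin{corollary}\label{cor-equi}
  Let $\kappa>0$ and $p^{\beta_n+\kappa}\leq H_p\leq p$. Let $x$ run over
  the points of $\Pp^{n-1}(\Qq)$ of height at most $H_p$ whose reduction
  lies in $U_p$. As $p\to+\infty$, the classes $\theta_p(x)$ become
  equidistributed with respect to the Haar probability measure of $G_c$.
\end{corollary}

When $H_p$ is close to $p^{\beta_n}$, these points occupy a vanishing
proportion of $\Pp^{n-1}(\Fp)$. So the corollary cannot be obtained from
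equidistribution in residue classes, which Cojocaru and
Shparlinski~\cite{CS} prove for $n=2$ and $H_p\geq p^{1/2+\kappa}$.

\subsection{Plan of the paper}

\begin{itemize}
\item Section~\ref{sec-prelim} states the results on sheaves and lattices
  which we quote.
\item Section~\ref{sec-shift} reduces short sums of any homogeneous
  function to complete sums in $n-1$ variables.
\item Section~\ref{sec-forms} bounds these complete sums for forms, and
  proves Theorem~\ref{th-boxes}.
\item Section~\ref{sec-restrict} studies the restriction of a homogeneous
  trace function to lines and hyperplanes. Theorem~\ref{th-trace} is then
  proved in Section~\ref{sec-induction}.
\item Section~\ref{sec-examples} proves Corollary~\ref{cor-equi} and gives
  examples.
\end{itemize}

\subsection*{Notation}

We write $e(z)=e^{2\pi iz}$, and $|x|$ for the Euclidean norm. We always
put $m=n-1$. The letter $k$ denotes a finite extension of $\Fp$. Our
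theorems are trivial for bounded $p$, so we assume that $p$ is large in
terms of the parameters on which the implied constants depend.

\section{Preliminaries on sheaves and lattices}\label{sec-prelim}

\subsection{Sheaves}

We fix a prime $\ell\neq p$ and identify $\overline{\Qq}_{\ell}$ with
$\Cc$. The trace function over $k$ of a complex $M$ is denoted
$t_M(x;k)$. The degree of a variety is the sum of the degrees of its
irreducible components.

We use the complexity of Sawin, for which the following facts are proved
in~\cite[\S\S\,6--7]{QST}. Kummer sheaves have bounded complexity. Bounded
complexity is preserved by tensor products, duals and direct summands, and
by $f^*$ and $Rf_!$ when $f$ and the varieties involved are defined by
boundedly many polynomials of bounded degree in a bounded number of
variables. The complexity bounds the rank and the Betti numbers. In
particular, a homogeneous trace function is bounded in terms of its
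complexity.

\begin{lemma}\label{lm-osc}
  Let $\mcF$ be lisse and pure of weight $0$ on a dense open subset $U$ of
  $\Aa^N_{\Fp}$. The following conditions are equivalent:
  \begin{enumerate}
  \item no geometric irreducible component of $\mcF$ is trivial;
  \item $H^{2N}_c(U_{\bFp},\mcF)=0$;
  \item $\sum_{x\in U(k)}t_{\mcF}(x;k)=o(|k|^N)$ as $|k|\to+\infty$.
  \end{enumerate}
  When they hold, this sum is $O(|k|^{N-1/2})$, with a constant depending
  only on $N$ and the complexity.
\end{lemma}

\begin{proof}
  By Deligne~\cite[3.4.1]{Deligne}, the sheaf is geometrically semisimple.
  Since $H^{2N}_c$ is a twist of the space of geometric coinvariants, (1)
  and (2) are equivalent. This group is pure of weight $2N$, and the other
  groups have weights at most $2N-1$ by~\cite[3.3.1]{Deligne}. The
  remaining assertions follow from the trace formula, because a non-empty
  sum of $j$-th powers of complex numbers of modulus $1$ does not tend to
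  $0$ as $j\to+\infty$.
\end{proof}

The same statement holds over any finite base field. We next state Xu's
principle, in the form given in~\cite[Th.\,2.4]{FKMS}.

\begin{theorem}\label{th-xu}
  Let $M$ be an $\ell$-adic complex on $\Aa^N_{\Fp}$, mixed of integral
  weights. Let $s\geq 1$ and $A$ be integers. Suppose that, for some $B$
  and for all $k$, we have
  \[
    \sum_{x\in k^N}|t_M(x;k)|^{2s}\leq B|k|^A.
  \]
  Then there is a decreasing sequence of closed subvarieties
  $X^{(w)}\subset\Aa^N$, indexed by $w\in\Zz$, such that
  $\dim X^{(w)}\leq A-sw$ and
  \[
    t_M(x;k)\ll|k|^{(w-1)/2}\qquad\text{for all $k$ and all }
    x\in k^N\setminus X^{(w)}(k).
  \]
  The degree of $X^{(w)}$ and the implied constant are bounded in terms of
  $N$ and the complexity of $M$.
\end{theorem}

To count points on the strata we use~\cite[Lemma 1.7]{Xu}, which gives the
following bound.

\begin{lemma}\label{lm-count}
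  Let $X\subset\Aa^N_{\Fp}$ be a closed subvariety and let
  $1\leq V\leq p$. The number of integral points of $[-V,V]^N$ which
  reduce to a point of $X$ is $O(V^{\dim X})$, with a constant depending
  only on $N$ and the degree of $X$.
\end{lemma}

\subsection{Lattices}\label{ssec-lattices}

Let $L$ be a Euclidean lattice of rank $m$, with successive minima
$\mu_1\leq\cdots\leq\mu_m$, and let $\gamma$ be the volume of the unit
ball of $\Rr^m$. The following facts are classical
(see~\cite{Cassels,Schmidt}), with constants depending only on $m$.

\begin{itemize}
\item We have $\mu_1\cdots\mu_m\asymp\det L$.
\item There is a basis of $L$ in which every $x\in L$ has coordinates
  $O(|x|/\mu_1)$.
\item The number of $x\in L$ with $|x|\leq R$ is
  $O(\prod_i(1+R/\mu_i))$. If $\mu_m\ll R$, it is equal to
  $\gamma R^m(\det L)^{-1}(1+O(\mu_m/R))$.
\end{itemize}

For a primitive vector $\xi\in\Zz^n$, the lattice
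$L_{\xi}=\{x\in\Zz^n: \xi\cdot x=0\}$ has rank $m$ and determinant
$|\xi|$. If $\xi_j\neq0$, it contains the $m$ independent vectors
$\xi_je_i-\xi_ie_j$ with $i\neq j$, so its minima are at most $|\xi|$.
Hence
\begin{equation}\label{eq-plane}
  |\{x\in L_{\xi}: |x|\leq X\}|\ll X^m/|\xi|\qquad\text{for }X\geq|\xi|.
\end{equation}

\section{General estimates for homogeneous functions}\label{sec-shift}

\subsection{Passage to complete sums}

No algebraic geometry is used in this section. For $K\colon\Fp^m\to\Cc$
and $\bfv=(v^{(1)},\ldots,v^{(2r)})\in(\Fp^m)^{2r}$, let
\[
  \Sigma_r(K;\bfv)=\sum_{z\in\Fp^m}\prod_{i=1}^r
  K(z+v^{(i)})\overline{K(z+v^{(i+r)})}.
\]
Given an integer $s\geq1$, we say that $K$ is \emph{$(s,C)$-regular} if,
for $r=ms$, we have
\begin{equation}\label{eq-regular}
  \sum_{\bfv\in[1,V]^{2rm}}|\Sigma_r(K;\bfv)|\leq CV^{2rm}p^{m/2}
\end{equation}
for all integers $V$ with $p^{1/(2s)}\leq V\leq p$.

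We index the coordinates of $\Fp^m$ by $2$, \ldots, $n$. For a function
$\Phi$ on $\Fp^n$, and for $a\in\Fp$ and $q\in\Fp^{\times}$, we put
\[
  K_{a,q}(z)=\Phi(az_2+q,z_2,\ldots,z_n).
\]
This is the restriction of $\Phi$ to the affine hyperplane $x_1-ax_2=q$.

\begin{proposition}\label{pr-shift}
  Let $n\geq2$, $t\geq0$ and $0<\kappa\leq1$. There are an integer
  $s=s(n,t,\kappa)$ and a real number $c=c(n,t)>0$ with the following
  property.

  Let $p^{\kappa}\leq H_1\leq\cdots\leq H_n\leq p$. Put
  \[
    N=H_1\cdots H_n,\qquad J=\prod_{i=2}^n\Bigl(1+\frac{H_1H_i}{p}\Bigr),
  \]
  and assume that
  \begin{equation}\label{eq-size}
    N\geq2^{-n}Jp^{m/2+\kappa}.
  \end{equation}
  Let $\Phi\colon\Fp^n\to\Cc$ satisfy $|\Phi|\leq C$ and
  $\Phi(\lambda x)=\omega(\lambda)\Phi(x)$ for a character $\omega$ of
  $\Fp^{\times}$. Assume that $K_{a,q}$ is $(s,C)$-regular for all
  $q\neq0$ and all $a$ outside a set $\mcE$ of size at most $C$. If
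  $H_1\neq H_2$, assume also that $0\notin\mcE$. Then
  \[
    S(\Phi,\Omega,g)\ll Np^{-c\kappa^2}
  \]
  for every convex subset $\Omega$ of the box~\eqref{eq-box} and every $g$
  of degree at most $t$. The implied constant depends only on $n$, $t$,
  $\kappa$ and $C$.
\end{proposition}

\subsection{Proof of Proposition~\ref{pr-shift}}

We fix the parameters
\begin{gather*}
  b=(t+1)\binom{m+t}{t},\qquad \eta=\frac{\kappa}{2b+52},\qquad
  s=\Bigl\lceil\frac1{2\eta}\Bigr\rceil,\qquad r=ms,\qquad
  \delta=\frac{\kappa\eta}{4m},\\
  V=\lceil p^{\eta}\rceil,\qquad A=p^{3\eta},\qquad Q=p^{10\eta},
\end{gather*}
and we will save a factor $p^{\delta}$. Note that $\delta\leq\eta$ and
$\delta\leq\kappa/(4r)$. Let $\mcB$ be the set of integral points of the
box, so that $|\mcB|\asymp N$. For integers $a$ and $q\geq1$, let
\[
  S_{a,q}=\sum_{\substack{x\in\Omega\cap\Zz^n\\ q\mid x_1-ax_2}}
  \Phi(x)e(g(x)).
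\]

\medskip
\emph{Step 1: covering by sublattices.} If $H_2>p^{2\eta}H_1$, we let
$\mcP$ consist of the single pair $(a,q)=(0,1)$, for which $S_{a,q}$ is
the whole sum. Otherwise, $\mcP$ is the set of pairs $(a,q)$ where
$1\leq a\leq A$, the class of $a$ is not in $\mcE$, and $q$ is a prime
with $Q<q\leq2Q$. In both cases, the function $K_{a,q}$ is
$(s,C)$-regular for $(a,q)\in\mcP$. We claim that it is enough to prove
\begin{equation}\label{eq-goal}
  S_{a,q}\ll\frac Nq\,p^{-\delta}\qquad\text{for }(a,q)\in\mcP.
\end{equation}

Only the second case needs an argument. Put
\[
  \rho(x)=|\{(a,q)\in\mcP: q\mid x_1-ax_2\}|,\qquad
  \rho_0=\sum_{(a,q)\in\mcP}\frac1q\gg\frac{A}{\log p}\gg p^{2\eta}.
\]
One condition $q\mid x_1-ax_2$ holds for $|\mcB|/q+O(N/H_1)$ points of
$\mcB$. The conditions attached to two distinct pairs $(a,q)$ and
$(a',q')$ hold together for $|\mcB|/(qq')+O(N/H_1)$ points. Indeed, if
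$q\neq q'$ they determine $x_1$ modulo $qq'$ in terms of $x_2$. If $q=q'$,
then $a\not\equiv a'\pmod q$ because $A<Q$, and they say that $q$ divides
both $x_1$ and $x_2$. Since $|\mcP|^2\ll p^{26\eta}\leq H_1$, we get
\[
  \sum_{x\in\mcB}(\rho(x)-\rho_0)^2\ll N\rho_0+\frac{|\mcP|^2N}{H_1}
  \ll N\rho_0.
\]
By the Cauchy--Schwarz inequality, it follows that
\[
  S(\Phi,\Omega,g)=\frac1{\rho_0}\sum_{(a,q)\in\mcP}S_{a,q}+O(Np^{-\eta}),
\]
which proves the claim.

\medskip
\emph{Step 2: shifting.} Fix $(a,q)\in\mcP$. We write the points in
$S_{a,q}$ as
\[
  x=(ay_2+qu,y),\qquad u\in\Zz,\quad y=(y_2,\ldots,y_n)\in\Zz^m.
\]
Then $|u|\leq U$, where $U=H_1$ in the first case and $U=2AH_2/Q$ in the
second. In both cases, our choice of parameters gives
\begin{equation}\label{eq-u}
  U\leq H_1,\qquad U<p,\qquad \frac{U^2V}{H_1H_2}\ll\frac{p^{-\eta}}q,
  \qquad \frac1{H_1}\ll\frac{p^{-\eta}}q.
\end{equation}

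The terms with $u=0$ contribute $O(N/H_1)$. For fixed $u\neq0$, the
variable $y$ runs over the set $\Omega_u$ of integral points of a convex
subset of a box with sides $2H_2$, \ldots, $2H_n$. Let $v\in[1,V]^m$ be
integral. Translating one coordinate at a time and using convexity, we see
that the symmetric difference of $\Omega_u$ and $\Omega_u+uv$ has size
$O(|u|VN/(H_1H_2))$. By~\eqref{eq-u}, we may therefore replace $y$ by
$y+uv$ in the summand of $S_{a,q}$, with a total error $O(Np^{-\eta}/q)$.
By homogeneity,
\[
  \Phi\bigl(a(y_2+uv_2)+qu,\,y+uv\bigr)=\omega(u)K_{a,q}(\bar uy+v),
\]
where $\bar u$ is the inverse of $u$ modulo $p$.

We now average over $v$. For fixed $(u,y)$, the phase is a real polynomial
in $v$ of degree at most $t$, which we discretize as Heath-Brown and
Pierce~\cite{HBP} do. Rounding each coefficient modulo $1$ to a multiple
of $V^{-t-1}$ changes the phase by $O(1/V)$ modulo $1$, and produces a
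polynomial in a fixed set $\mcN$ of size at most $V^b$. Let
\[
  M(z)=\max_{h\in\mcN}\Bigl|\frac1{V^m}\sum_{v\in[1,V]^m}
  K_{a,q}(z+v)e(h(v))\Bigr|,
\]
and let $\nu(z)$ be the number of pairs $(u,y)$ with $u\neq0$,
$y\in\Omega_u$ and $\bar uy=z$ in $\Fp^m$. We obtain
\begin{equation}\label{eq-shifted}
  |S_{a,q}|\leq\sum_{z\in\Fp^m}\nu(z)M(z)+O\Bigl(\frac Nq\,p^{-\eta}\Bigr).
\end{equation}

\medskip
\emph{Step 3: H\"older's inequality.} Since $q\ll H_1$, we have
$\sum_z\nu(z)\ll N/q$.

The sum $\sum_z\nu(z)^2$ counts solutions of the congruences
$y_iu'\equiv y'_iu\pmod p$, for $2\leq i\leq n$. Fix $u$ and $u'$, and put
$\sigma=\gcd(u,u')/\max(|u|,|u'|)$, so that $1/H_1\leq\sigma\leq1$. The
integer $y_iu'-y_i'u$ is a multiple of $p$ in an interval of length
$O(H_1H_i)$, so it takes $O(1+H_1H_i/p)$ values. Each value arises from
$O(1+\sigma H_i)=O(\sigma H_i)$ pairs $(y_i,y'_i)$. As
$\sigma^m\leq\sigma$, we get
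\[
  \sum_z\nu(z)^2\ll\frac{JN}{H_1}\sum_{1\leq u,u'\leq H_1}
  \frac{\gcd(u,u')}{\max(u,u')}\ll JN\log p.
\]

Finally, we bound the maximum in $M(z)^{2r}$ by the sum over $\mcN$, and
expand the power. Since $V\geq p^{1/(2s)}$, the bound~\eqref{eq-regular}
applies and gives
\[
  \sum_zM(z)^{2r}\ll V^bp^{m/2}.
\]
These three estimates yield
\begin{align*}
  \sum_z\nu(z)M(z)
  &\leq\Bigl(\sum_z\nu(z)\Bigr)^{1-\frac1r}
    \Bigl(\sum_z\nu(z)^2\Bigr)^{\frac1{2r}}
    \Bigl(\sum_zM(z)^{2r}\Bigr)^{\frac1{2r}}\\
  &\ll\frac Nq\Bigl(\frac{Jp^{m/2}}{N}\,q^2V^b\log p\Bigr)^{\frac1{2r}}.
\end{align*}
We have $q^2V^b\log p\ll p^{(b+21)\eta}\leq p^{\kappa/2}$.
By~\eqref{eq-size}, the last expression is $O(Np^{-\kappa/(4r)}/q)$.
Together with~\eqref{eq-shifted}, this proves~\eqref{eq-goal} and the
proposition.\qed

\section{Stratification for forms and proof of
  Theorem~\ref{th-boxes}}\label{sec-forms}

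The next statement is a variant of Xu's theorem on multiplicative
character sums~\cite{Xu}. We derive it from Theorem~\ref{th-xu} by his
method of exchanging the two sets of variables in a moment.

\begin{proposition}\label{pr-forms}
  Let $f\in\Fp[Z_2,\ldots,Z_n]$ be a non-zero polynomial of degree at most
  $d<p$. Write $f=f_1^{\Delta}f_0$, where $f_0$ is free of $\Delta$-th
  powers. Assume that $f_0$ is invariant under no non-zero translation of
  $\bFp^m$. Then, for every $s\geq1$, the function $\chi\circ f$ is
  $(s,C)$-regular, with $C$ depending only on $m$, $d$ and $s$.
\end{proposition}

\begin{proof}
  For $j\geq 1$, let $\Sigma_j(\bfv;k)$ be the sum
  $\Sigma_j(\chi\circ f;\bfv)$ formed over $k$, with the character
  $\chi\circ N_{k/\Fp}$. We first show that
  \begin{equation}\label{eq-weak}
    \Sigma_s(\bfz;k)\ll|k|^{m-1/2}
  \end{equation}
  for all but $O(|k|^{ms})$ tuples $\bfz\in(k^m)^{2s}$, with constants
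  independent of $k$.

  Let $h$ run over the irreducible factors of $f_0$ over $\bFp$. Their
  multiplicities are less than $\Delta$. Let $W_h$ be the group of
  translations which fix $h$. If $w\in W_h$, then $h(Z+\lambda w)-h(Z)$
  vanishes for all $\lambda\in\Fp$, hence for all $\lambda$ since $d<p$.
  So $W_h$ is a linear subspace. By assumption, the intersection of the
  spaces $W_h$ is zero. We can therefore choose a basis $\varphi_1$,
  \ldots, $\varphi_m$ of the linear forms on $\bFp^m$, each of which
  vanishes on some $W_h$.

  Suppose that some $h(Z+z^{(i)})$ divides none of the $f_0(Z+z^{(j)})$
  with $j\neq i$. The rank one sheaf underlying $\Sigma_s(\bfz;k)$ is then
  ramified along the corresponding divisor, and Lemma~\ref{lm-osc}
  gives~\eqref{eq-weak}.

  In the opposite case, for all $h$ and $i$, there is $j\neq i$ such that
  $h(Z+z^{(i)}-z^{(j)})$ is proportional to an irreducible factor of
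  $f_0$. A translation preserves the leading form of $h$, so this confines
  $z^{(i)}-z^{(j)}$ to at most $d$ cosets of $W_h$. Thus, for each $l$ and
  each $i$, there is $j\neq i$ such that
  $\varphi_l(z^{(i)})-\varphi_l(z^{(j)})$ belongs to a fixed finite set. A
  graph on $2s$ vertices without isolated vertex has at most $s$
  components. Hence $(\varphi_l(z^{(i)}))_i$ lies in a fixed finite union
  of affine spaces of dimension at most $s$, and $\bfz$ lies in a fixed
  finite union of affine spaces of dimension at most $ms$. Each of these
  has at most $|k|^{ms}$ points with coordinates in $k$, which proves the
  claim.

  Now let $r=ms$. Expanding both sides shows that
  \[
    \sum_{\bfv\in(k^m)^{2r}}|\Sigma_r(\bfv;k)|^{2s}
    =\sum_{\bfz\in(k^m)^{2s}}|\Sigma_s(\bfz;k)|^{2r}.
  \]
  By~\eqref{eq-weak} and the trivial bound, the right-hand side is
  \[
    \ll|k|^{ms+2rm}+|k|^{2ms+2rm-r}\ll|k|^{2rm+ms}.
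  \]
  The function $\Sigma_r(\bfv;k)$ is the trace function of the direct
  image with compact support, under $(z,\bfv)\mapsto\bfv$, of a tensor
  product of Kummer sheaves. This complex is mixed of integral weights
  by~\cite[3.3.1]{Deligne}, and its complexity is bounded in terms of $m$,
  $d$ and $s$. Theorem~\ref{th-xu} provides subvarieties $X^{(m+j)}$ of
  $\Aa^{2rm}$, of bounded degree and of codimension at least $js$, outside
  which the sum over $\Fp$ is $O(p^{(m+j-1)/2})$. The sum is always at
  most $p^m$. By Lemma~\ref{lm-count}, we conclude that
  \[
    \sum_{\bfv\in[1,V]^{2rm}}|\Sigma_r(\bfv;\Fp)|
    \ll\sum_{j=0}^mV^{2rm-js}p^{(m+j)/2}\ll V^{2rm}p^{m/2}
  \]
  for $p^{1/(2s)}\leq V\leq p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-boxes}]
  We apply Proposition~\ref{pr-shift} with $\Phi=\chi\circ F$ and
  $\mcE=\emptyset$. Since $H_i\leq p^{1/2}$, we have $J\leq2^m$ and
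  $H_1\geq Np^{-m/2}\geq p^{\kappa}$. So the conditions on the box hold.

  We have $K_{a,q}=\chi\circ f$, where $f(z)=F(az_2+q,z)$ is a
  dehomogenization of $F$. Its part free of $\Delta$-th powers is
  $f_0(z)=F_0(az_2+q,z)$. Suppose that $f_0$ is fixed by a translation
  $w\neq0$, hence by all its multiples. By homogeneity, $F_0$ is then
  invariant along the vector $(aw_2,w)$, so its derivative in that
  direction vanishes. This is a linear condition on the direction, with
  coefficients in $\Fp$, so it has a non-zero solution over $\Fp$. As
  $d<p$, the form $F_0$ is a polynomial in $n-1$ linear forms, contrary to
  admissibility. Proposition~\ref{pr-forms} therefore applies to every
  $K_{a,q}$.
\end{proof}

\section{Restriction to lines and hyperplanes}\label{sec-restrict}

In this section, $\Phi$ is an oscillating homogeneous trace function on
$\Fp^n$, with data $(P,\mcF,\omega)$.

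\subsection{Affine lines in the plane}

\begin{proposition}\label{pr-lines}
  Suppose that $n=2$. Let $a\in\Fp$ satisfy $P(a,1)\neq0$, and let
  $q\in\Fp^{\times}$. For every $s\geq1$, the function $K_{a,q}$ is
  $(s,C)$-regular, with $C$ depending only on $s$ and the complexity of
  $\Phi$.
\end{proposition}

\begin{proof}
  Let $\mcG$ be the pullback of $\mcF$ by $z\mapsto(az+q,z)$. It has
  bounded complexity, and it is lisse outside the set $T\subset\bFp$ of
  zeros of $P(az+q,z)$, which has at most $\deg P$ elements. We claim that
  every geometric irreducible component of $\mcG$ is ramified at some
  point of $T$.

  Let $\mcG'$ be the pullback of $\mcF$ by $z\mapsto(a+q/z,1)$. It is
  lisse at $\infty$ because $P(a,1)\neq0$. By homogeneity, the sheaves
  $\mcG$ and $\mcL_{\omega}\otimes\mcG'$ have the same trace functions
  over all $k$ at the non-zero points outside $T$. By the Chebotarev
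  density theorem, they have the same geometric components. The inertia
  group at $\infty$ thus acts on each component of $\mcG$ through the tame
  character of $\mcL_{\omega}$. A component which is unramified on $\Aa^1$
  must then be trivial, since $\Aa^1$ has trivial geometric tame
  fundamental group. This forces $\omega=1$. But then
  \[
    \sum_{x\in k^2}\Phi(x;k)
    =(|k|-1)\Bigl(\sum_{z\in k}\Phi(az+q,z;k)+\Phi(a,1;k)\Bigr),
  \]
  and Lemma~\ref{lm-osc}, applied to $\mcF$ and then to $\mcG$, shows that
  $\mcG$ has no trivial component. The claim follows, and it also holds
  for the dual $\mcG^{\vee}$.

  Here $m=1$ and $r=s$. Given $\bfv$, let $\mcG_i$ be the pullback by
  $z\mapsto z+v^{(i)}$ of $\mcG$ if $i\leq r$, and of $\mcG^{\vee}$ if
  $i>r$. Then $\Sigma_r(K_{a,q};\bfv)$ is the sum of the trace function of
  $\bigotimes_i\mcG_i$. Suppose that there is an index $i$ such that
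  $v^{(i)}-v^{(j)}\notin T-T$ for all $j\neq i$. The sheaf
  $\mcH=\bigotimes_{j\neq i}\mcG_j$ is then lisse at each point of
  $T-v^{(i)}$. If $\mcG_i\otimes\mcH$ had non-zero geometric coinvariants,
  there would be a non-zero geometric morphism $\mcG_i\to\mcH^{\vee}$ on a
  dense open set. Its image would be unramified on $T-v^{(i)}$, as a
  subsheaf of $\mcH^{\vee}$, and on the rest of $\Aa^1$, as a quotient of
  $\mcG_i$. This contradicts the claim. So
  $\Sigma_r(K_{a,q};\bfv)\ll p^{1/2}$ by Lemma~\ref{lm-osc}.

  For the other tuples, the graph which joins $i\neq j$ when
  $v^{(i)}-v^{(j)}\in T-T$ has no isolated vertex. There are $O(V^r)$ such
  tuples in $[1,V]^{2r}$ when $V\leq p$. The left-hand side
  of~\eqref{eq-regular} is therefore $O(V^{2r}p^{1/2}+V^rp)$, which is
  $O(V^{2r}p^{1/2})$ when $V^r\geq p^{1/2}$.
\end{proof}

\subsection{Hyperplanes through the origin}

\begin{proposition}\label{pr-hyperplanes}
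  Suppose that $n\geq3$. There is a closed subvariety
  $Z\subset\Aa^n_{\Fp}$ of dimension at most $n-1$ with the following
  property. Let $\xi\in\Fp^n$ be non-zero and outside $Z$, and let $\iota$
  be a linear isomorphism from $\Aa^{n-1}_{\Fp}$ onto the hyperplane
  $\xi\cdot x=0$. Then $\Phi\circ\iota$ is either zero or an oscillating
  homogeneous trace function. The degree of $Z$ and the complexity of
  $\Phi\circ\iota$ are bounded in terms of $n$ and the complexity of
  $\Phi$.
\end{proposition}

\begin{proof}
  The function
  \[
    \Psi(\xi;k)=\sum_{x\in k^n,\ \xi\cdot x=0}\Phi(x;k)
  \]
  is the trace function of a complex on $\Aa^n$ of bounded complexity,
  mixed of integral weights. Two non-zero vectors of $k^n$ are both
  orthogonal to exactly $|k|^{n-2}$ vectors $\xi$ if they are independent,
  and to $|k|^{n-1}$ vectors otherwise. There are at most $|k|^{n+1}$
  pairs of the second kind. Since $\Phi(0;k)=0$ and $n\geq3$,
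  Lemma~\ref{lm-osc} gives
  \[
    \sum_{\xi\in k^n}|\Psi(\xi;k)|^2
    =|k|^{n-2}\Bigl|\sum_{x\in k^n}\Phi(x;k)\Bigr|^2+O(|k|^{2n})
    \ll|k|^{3n-3}.
  \]
  We apply Theorem~\ref{th-xu} with $s=1$ and take $Z=X^{(2n-2)}$. Then
  $\dim Z\leq n-1$, and $\Psi(\xi;k)\ll|k|^{n-3/2}$ for all $k$ when
  $\xi\notin Z$.

  If $P\circ\iota=0$, then $\Phi\circ\iota=0$. Otherwise $\Phi\circ\iota$
  is the homogeneous trace function with data
  $(P\circ\iota,\iota^*\mcF,\omega)$, which has bounded complexity. Its
  complete sum is $\Psi(\xi;k)=o(|k|^{n-1})$, so it is oscillating by
  Lemma~\ref{lm-osc}.
\end{proof}

\section{Rational hyperplanes and proof of
  Theorem~\ref{th-trace}}\label{sec-induction}

\subsection{A covering of the primitive vectors}

In this subsection $n\geq3$, and implied constants depend only on $n$.

\begin{lemma}\label{lm-pairs}
  For $X$, $Y>0$, the number of pairs $(x,\xi)$ of non-zero vectors of
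  $\Zz^n$ with $|x|\leq X$, $|\xi|\leq Y$ and $\xi\cdot x=0$ is
  $O((XY)^m)$.
\end{lemma}

\begin{proof}
  We may assume that $1\leq Y\leq X$. A primitive vector $\xi$ has at most
  $Y/|\xi|$ positive multiples of length at most $Y$. By~\eqref{eq-plane},
  the number of pairs is
  \[
    \ll X^mY\sum_{0<|\xi|\leq Y}|\xi|^{-2}\ll X^mY^{n-1}.\qedhere
  \]
\end{proof}

\begin{lemma}\label{lm-cover}
  Let $H$, $W\geq1$ and $R=W^mH^{1/m}$. For a primitive vector $x$, let
  $\tau(x)$ be the number of non-zero $\xi\in L_x$ with $|\xi|\leq R$.
  Then
  \[
    \sum_{\substack{|x|\leq nH\\ x\ \mathrm{primitive}}}
    \Bigl|\frac{|x|\,\tau(x)}{\gamma R^m}-1\Bigr|\ll\frac{H^n}W.
  \]
\end{lemma}

\begin{proof}
  Let $\mu_1$, \ldots, $\mu_m$ be the minima of $L_x$, and define $w=w(x)$
  by $\mu_1=H^{1/m}/w$. Recall that $\mu_1\cdots\mu_m\asymp|x|\ll H$.

  If $w\leq W$, then $\mu_m\ll H\mu_1^{1-m}\leq R/W$. Hence
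  $\tau(x)+1=\gamma R^m|x|^{-1}(1+O(1/W))$. Since $|x|/R^m\ll1/W$, the
  summand is $O(1/W)$.

  If $w>W$, we use the upper bound
  \[
    \frac{|x|\,\tau(x)}{R^m}\ll\prod_{i=1}^m\Bigl(1+\frac{\mu_i}R\Bigr)
    \ll\prod_{i=1}^m\max(1,\mu_iH^{-1/m})\ll w^{m-1}.
  \]
  For the last step, note that the numbers $\mu_iH^{-1/m}$ are at least
  $1/w$ and have product $O(1)$. If one of them exceeds $1$, then at most
  $m-1$ of them are less than $1$. By Lemma~\ref{lm-pairs} with $X=nH$ and
  $Y=H^{1/m}/w_0$, there are $O(H^nw_0^{-m})$ vectors $x$ with $w(x)>w_0$.
  Those with $w_0<w(x)\leq2w_0$ therefore contribute $O(H^n/w_0)$. We
  conclude by summing over $w_0=2^jW$ for $j\geq0$.
\end{proof}

\subsection{Induction on the dimension}

We now prove Theorem~\ref{th-trace}. Each of its two bounds implies the
other, with $c$ replaced by $c/2$. Indeed, let $g_j(x)=g(jx)$ and
$1\leq E<p$. Sorting the vectors by their content, we find
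\[
  S(\Phi,\Omega,g)=\sum_{j\leq E}\omega(j)S^*(\Phi,j^{-1}\Omega,g_j)
  +O(H^n/E).
\]
M\"obius inversion gives the same formula with $S$ and $S^*$ exchanged and
a factor $\mu(j)$ inserted. The sets $j^{-1}\Omega$ are convex subsets of
$[-H,H]^n$, so it suffices to take $E=p^{c\kappa^2/2}$.

For $n=2$, we apply Proposition~\ref{pr-shift} with $H_1=H_2=H$, and with
$\mcE$ the set of zeros of $P(X,1)$. Condition~\eqref{eq-size} follows
from $H^2\geq p^{1/2+2\kappa}$ and $\kappa\leq1/4$. The regularity
hypothesis is Proposition~\ref{pr-lines}.

Let $n\geq3$, and assume that the theorem holds in dimension $m=n-1$. Let
$p^{-\delta'}$ be the saving which it gives when $\kappa$ is replaced by
$3\kappa/4$. We may suppose that $\delta'\leq1/(2n)$. Put
\[
  W=p^{\delta'/(2n)},\qquad R=W^mH^{1/m}.
\]
We will show that $S^*(\Phi,\Omega,g)\ll H^n/W$, which is a saving of the
required form. Since $W\leq p^{1/(4n^2)}$ and $H\geq p^{m/(2n)}$, we have
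\begin{equation}\label{eq-w}
  W^2\leq H^{1/m^2},\qquad W^3\leq R\leq H.
\end{equation}

We insert the weight of Lemma~\ref{lm-cover}, and write each non-zero
vector as a positive multiple of a primitive one. This gives
\begin{equation}\label{eq-decomp}
  S^*(\Phi,\Omega,g)=\frac1{\gamma R^m}
  \sum_{\substack{|\xi|\leq R\\ \xi\ \mathrm{primitive}}}
  \Bigl\lfloor\frac R{|\xi|}\Bigr\rfloor T(\xi)+O\Bigl(\frac{H^n}W\Bigr),
\end{equation}
where
\[
  T(\xi)=\sum_{\substack{x\in\Omega\cap L_{\xi}\\ x\ \mathrm{primitive}}}
  |x|\,\Phi(x)e(g(x)).
\]
By~\eqref{eq-plane}, we have the trivial bound $T(\xi)\ll H^n/|\xi|$. We
use it for three kinds of vectors $\xi$.

\begin{itemize}
\item The vectors with $|\xi|\leq R/W$ contribute to~\eqref{eq-decomp} an
  amount
  \[
    \ll H^nR^{1-m}\sum_{0<|\xi|\leq R/W}|\xi|^{-2}\ll H^nW^{2-n}\leq H^n/W.
  \]
  Any other single vector contributes $O(W^2H^nR^{-n})$.

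\item By Lemma~\ref{lm-pairs}, there are $O(R^nW^{-2m})$ vectors $\xi$ for
  which $L_{\xi}$ has first minimum at most $R^{1/m}W^{-2}$. Since
  $m\geq2$, those not already treated contribute $O(H^n/W^2)$.

\item By Lemma~\ref{lm-count}, there are $O(R^{n-1})$ vectors whose
  reduction lies in the variety $Z$ of Proposition~\ref{pr-hyperplanes}.
  Those not already treated contribute $O(W^2H^n/R)$, which is $O(H^n/W)$
  by~\eqref{eq-w}.
\end{itemize}

Let $\xi$ be one of the remaining vectors. We choose a basis of $L_{\xi}$
as in Section~\ref{ssec-lattices}, and view it as a linear map
$\iota\colon\Rr^m\to\Rr^n$ sending $\Zz^m$ onto $L_{\xi}$. The integral
points of $\iota^{-1}(\Omega)$ lie in $[-X,X]^m$, where
\[
  X=C_nHW^2R^{-1/m}=C_nWH^{1-1/m^2}
\]
for some constant $C_n\geq1$. By~\eqref{eq-w}, we have $X\leq H\leq p$.
The identity
\[
  \Bigl(1-\frac1{m^2}\Bigr)\beta_n=\frac{n(n-2)}{(n-1)^2}\cdot
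  \frac{n-1}{2n}=\beta_{n-1}
\]
shows that $X\geq p^{\beta_{n-1}+3\kappa/4}$.

The lattice $L_{\xi}$ is a direct summand of $\Zz^n$. Hence $\iota(y)$ is
primitive exactly when $y$ is, and $\iota$ reduces modulo $p$ to an
isomorphism onto the hyperplane $\xi\cdot x=0$. By
Proposition~\ref{pr-hyperplanes}, either $\Phi\circ\iota=0$ or the
induction hypothesis applies to it, with the polynomial $g\circ\iota$. We
remove the factor $|x|$ by writing
\[
  |x|=\int_0^{nH}\bigl(1-\mathbf{1}_{|x|\leq\lambda}\bigr)\,d\lambda,
\]
which only introduces the intersections of $\Omega$ with balls. These are
convex, so
\[
  T(\xi)\ll HX^mp^{-\delta'}\ll H^nW^{2m}R^{-1}p^{-\delta'}.
\]
There are $O(R^n)$ remaining vectors, and they satisfy $R/|\xi|\leq W$.
Their contribution to~\eqref{eq-decomp} is therefore
$O(H^nW^{2m+1}p^{-\delta'})=O(H^n/W)$. This completes the induction and
the proof of Theorem~\ref{th-trace}.\qed

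\section{Equidistribution and examples}\label{sec-examples}

\subsection{Proof of Corollary~\ref{cor-equi}}

We may assume that $\kappa\leq1/4$. The cube $[-H_p,H_p]^n$ contains
$\gg H_p^n$ primitive vectors, and each rational point corresponds to two
of them. By Lemma~\ref{lm-count}, only $O(H_p^{n-1})$ of them reduce to a
point outside $U_p$.

Let $\pi$ be a non-trivial irreducible representation of $G$. The sheaf
$\pi(\mcF_p)$ is pure of weight $0$, geometrically irreducible and
geometrically non-trivial. It is a direct summand of a fixed tensor
construction on $\mcF_p$ and its dual. Its pullback to the cone therefore
defines a homogeneous trace function of bounded complexity, which is
oscillating by Lemma~\ref{lm-osc}. The bound for $S^*$ in
Theorem~\ref{th-trace} shows that the average of
$\operatorname{Tr}\pi(\theta_p(x))$ tends to $0$. The corollary follows
from the Weyl criterion.\qed

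\subsection{Galois covers}

Let $Y_p\to U_p$ be a geometrically connected \'etale Galois cover with a
fixed finite group $G$, defined by boundedly many equations of bounded
degree in a bounded number of variables. The corollary, applied to the
direct image of the constant sheaf, is a Chebotarev theorem for the points
of height at most $p^{\beta_n+\kappa}$. In particular, for large $p$, every
conjugacy class of $G$ is the Frobenius class of such a point. This holds
uniformly in the coefficients of the equations.

\subsection{Kloosterman sums}

Let $f$ be a non-constant quotient of two forms over $\Fp$ of the same
bounded degree, and write
\[
  \sum_{y\in\Fp^{\times}}e\Bigl(\frac{f(x)y+\bar y}{p}\Bigr)
  =2\sqrt p\,\cos\theta_p(x),\qquad 0\leq\theta_p(x)\leq\pi,
\]
at the points where neither form vanishes. By Katz~\cite{GKM}, the
normalized Kloosterman sheaf has arithmetic and geometric monodromy group
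$\mathbf{SL}_2$. This group is connected, so it is unchanged by pullback
along the dominant map $f$. The angles $\theta_p(x)$ thus follow the
Sato--Tate law as $x$ runs over the points of height at most
$p^{\beta_n+\kappa}$.

\subsection{Plane curves}

Let $d\geq3$ and $n=(d+1)(d+2)/2$, and let $U_p$ be the space of smooth
plane curves of degree $d$. The first cohomology of the universal curve,
normalized to have weight $0$, has the full symplectic group as monodromy
group (see~\cite[4.4.1]{Deligne} and~\cite[Ch.\,11]{KS}). Hence the
normalized Frobenius classes modulo $p$ of the plane curves with coprime
integral coefficients of size at most $p^{1/2-1/((d+1)(d+2))+\kappa}$
become equidistributed in $\mathrm{USp}_{(d-1)(d-2)}(\Cc)$.

\end{document}
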